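\documentclass[11pt]{article}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Sylvester--Gallai configurations and incidence bounds over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be a set of $n$ points in a projective space over a field $\F$, and suppose that the span of any $k$ independent points of $P$ contains a further point of $P$. We prove that
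\[
\rank P\ll k\quad\text{in characteristic }0,\qquad \rank P\ll k(1+\log_p n)\quad\text{in characteristic }p.
\]
This settles a conjecture of Saxena and Seshadhri. We also prove the fractional Sylvester--Gallai theorem in characteristic $p$, with the bound $O(\delta^{-1}(1+\log_p n))$. Both results come from a new estimate for weighted collinear triples. Its proof uses a pencil argument to reduce to small configurations, which are then treated with polynomials. The estimate for small configurations also shows that Kelly's theorem holds when $p\ge 2n^{3/2}$, and that Langer's form of Hirzebruch's inequality holds when $p\ge 3n^2$.
\end{abstract}
\tableofcontents

\section{Introduction}
This paper concerns the dimension of finite point sets with many linear dependencies, over fields of any characteristic. By the Sylvester--Gallai theorem, a finite set of real points is collinear if every line through two of its points contains a third. Kelly \cite{Kelly} showed that over $\mathbb C$ such a set is coplanar. In characteristic $p$, the projective spaces over $\F_p$ are examples of every dimension, and the question becomes how quickly the dimension can grow with the number of points.

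Let $V$ be a finite-dimensional vector space over a field $\F$. \emph{Points} and \emph{lines} are subspaces of $V$ of dimension one and two. A \emph{configuration} is a finite set $P$ of points, and its \emph{rank} is the dimension of its span. For $k\ge2$, we say that $P$ is \emph{$\SG_k$-closed} if the span of any $k$ independent points of $P$ contains at least $k+1$ points of $P$. Let $\SG_k(\F,n)$ be the largest rank of an $\SG_k$-closed configuration of at most $n$ points. This quantity controls the rank of depth-three polynomial identities \cite{KS,SS}. To our knowledge, the best previous estimates are the following.\footnote{We write $X\ll Y$ or $X=O(Y)$ when $X\le CY$ for an absolute constant $C$. In particular, $C$ does not depend on the field.}

\begin{theorem}\label{th:known}
Let $k,n\ge2$.
\begin{enumerate}
\item \textup{(Hansen \cite{Hansen}, Bonnice--Edelstein \cite{BE})} $\SG_k(\mathbb R,n)\le 2(k-1)$.
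\item \textup{(Geelen--Kroeker \cite{GK})} $\SG_k(\mathbb C,n)<4^{k-1}$.
\item \textup{(Saxena--Seshadhri \cite{SS})} $\SG_k(\F,n)\ll k\log n$ for every field $\F$.
\end{enumerate}
\end{theorem}

Put
\[
\lambda(n):=\begin{cases}1&\text{if }\operatorname{char}\F=0,\\ 1+\log_p n&\text{if }\operatorname{char}\F=p.\end{cases}
\]
Saxena and Seshadhri \cite{SS} proposed the following strengthening of their bound.

\begin{conjecture}\label{conj}
For every field $\F$, we have $\SG_k(\F,n)\ll k\,\lambda(n)$.
\end{conjecture}

One cannot hope for more. Place $j$ copies of the projective space $\mathrm{PG}(t-1,p)$ in independent subspaces. The resulting configuration has rank $jt$ and $j(p^t-1)/(p-1)$ points, and it is $\SG_k$-closed when $j=k-1$. This shows that $\SG_k(\F,n)\gg k\lambda(n)$ whenever $n\ge k^2$. In characteristic zero, $k-1$ independent points give the same conclusion.

Our main result confirms the conjecture in every characteristic.

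\begin{theorem}\label{th:main}
Let $\F$ be any field and let $k\ge2$. Every $\SG_k$-closed configuration of $n$ points over $\F$ has rank $O(k\,\lambda(n))$.
\end{theorem}

Over $\mathbb C$, this replaces the exponential bound in Theorem \ref{th:known} by a linear one. A linear bound was obtained in \cite{DSW} for a weaker conclusion, in which one looks for a flat that has all but one of its points in a smaller flat. In characteristic $p$, Theorem \ref{th:main} saves a factor of $\log p$, and the rank is $O(k)$ as soon as $n\le p^{O(1)}$.

The same method gives a fractional theorem. A line is \emph{special} if it contains at least three points of $P$, and a pair of distinct points of $P$ is special if it spans such a line. We call $P$ a \emph{$\delta$-SG configuration} if each of its $n\ge2$ points forms a special pair with at least $\delta(n-1)$ others.

\begin{theorem}\label{th:delta}
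Over any field, a $\delta$-SG configuration of $n$ points has rank $O(\delta^{-1}\lambda(n))$.
\end{theorem}

In characteristic zero, Theorem \ref{th:delta} is due to Dvir, Saraf, and Wigderson \cite{DSW}, following Barak, Dvir, Wigderson, and Yehudayoff \cite{BDWY}; see \cite{DGOS} for a better constant. Those proofs use matrix scaling, and they transfer to characteristic $p$ only when $p$ is at least exponential in $n$. Over the prime field $\F_p$, Bhattacharyya, Dvir, Saraf, and Shpilka \cite{BDSS} proved the bound $(p/\delta)^{O(1)}+O(\delta^{-1}\log_p n)$. Theorem \ref{th:delta} removes the power of $p/\delta$ and applies to all fields of characteristic $p$. The example above, with $j$ of order $1/\delta$, shows that it is sharp for configurations of at most $n$ points once $n\ge(p+1)\delta^{-2}$.

We deduce both theorems from an incidence bound. A \emph{weight} on $P$ is a function $w\colon P\to[0,\infty)$. We write $w(U)$ for the total weight in a subspace $U$, and put $|w|=w(V)$. The weight is \emph{feasible} if $w(U)\le\dim U$ for every $U$. Define
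\[
Q(w):=\sum_{\ell}\ \sum_{\{x,y,z\}\subset P\cap\ell}\frac{w_xw_yw_z}{w(\ell)},
\]
where $\ell$ runs over the lines of positive weight and the inner sum is over three-element sets.

\begin{theorem}\label{th:triples}
If $w$ is a feasible weight on a configuration of $n$ points, then $Q(w)\ll\lambda(n)|w|$.
\end{theorem}

For instance, if every subspace $U$ contains at most $d\dim U$ points of $P$, then $P$ has $O(\lambda(n)dn)$ special pairs. The field enters the proof of Theorem \ref{th:triples} only through the next result, which is effective when $n$ is small compared with the characteristic.

\begin{theorem}\label{th:small}
Let $P$ be a configuration of $n$ points spanning a space $V$ of dimension $r$. Let $K$ be a positive integer, with $K\le p$ if $\operatorname{char}\F=p>0$. Let $m$ be a weight on $P$ with positive integer values such that $|m|=rK$ and $m(U)\le K\dim U$ for all $U$. For a special line $\ell$, let $a_\ell$ be the second largest weight on $\ell$, and let $B_\ell$ be the weight left on $\ell$ after its two heaviest points are removed. Then
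\[
\sum_{\ell\text{ special}}B_\ell(B_\ell+2a_\ell)\le 2\Big(rK^2-\sum_{x\in P}m_x^2+r^2n^2\Big).
\]
\end{theorem}

\paragraph{Main ideas of the proof of Theorem \ref{th:triples}.}
The plan resembles the proof of the incidence bound of Lund, Pham, and Vinh \cite{LPV}, which develops an argument of Bourgain, Katz, and Tao \cite{BKT}. They prune a configuration until all degrees are large, and then keep only the points on the pencil through one well-chosen point. This piece still has many incidences, and it is structured enough for a stronger theorem, with a condition on the characteristic, to apply.

We prune by maximizing a ratio close to $Q(w)/|w|$ over all subsets and projections of $P$, in the spirit of Mader's argument for graph minors \cite{Mader}. Projection from a point cannot increase this ratio. It follows that the pencil of special lines through a suitable point is almost closed under taking third points, so that a positive proportion of its pairs are special. We then project this dense piece from random points. By Theorem \ref{th:small} and a correlation bound of Huh, Schr\"oter, and Wang \cite{HSW}, every $O(1)$ projections lower the entropy by $\gg\log p$. The initial entropy is at most $\log n$, which gives the result.

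Theorem \ref{th:small} also carries two classical complex theorems to fields of polynomially large characteristic.

\begin{corollary}\label{cor:kelly}
Let $P$ be a configuration of $n$ points over a field of characteristic $p$.
\begin{enumerate}
\item If $p\ge2n^{3/2}$ and every pair of points of $P$ is special, then $P$ has rank at most $3$.
\item Suppose that $p\ge3n^2$, that $P$ has rank $3$, and that no line contains more than $2n/3$ points of $P$. If $t_s$ is the number of lines with exactly $s$ points of $P$, then
\[
t_2+\tfrac34t_3\ge n+\sum_{s\ge5}\Big(\frac{s^2}{4}-s\Big)t_s .
\]
\end{enumerate}
\end{corollary}

Over $\mathbb C$, the second statement is Langer's strengthening \cite{Langer} of Hirzebruch's inequality \cite{Hirz}, and de Borbon and Panov \cite{dBP} proved a version in higher rank. In characteristic $p$, inequalities of this type were known for arrangements that lift modulo $p^2$ \cite{Langer2}. The first statement needs some restriction on $n$. If $p\equiv1\pmod 3$, the cone in $\mathrm{PG}(3,p)$ over the Hesse configuration has rank $4$ and $9p+1$ points, and all its pairs are special.

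Two further comments may be useful.

First, Saxena and Seshadhri \cite{SS} proved that a simple and minimal $\Sigma\Pi\Sigma(k,d)$ identity over a field with more than $d$ elements has rank at most $2k^2+k\,\SG_k(\F,d)$. We may always extend the field, so Theorem \ref{th:main} bounds this rank by $O(k^2\lambda(d))$. The bound in \cite{SS} is $O(k^2)$ over $\mathbb R$ and $O(k^2\log d)$ in general.

Second, the Szemer\'edi--Trotter theorem was recently proved in characteristic $p$ by Lewko \cite{Lewko} and by Miao and Xie \cite{MX}. It gives no information about three-point lines, and we do not use it. Our proof of Theorem \ref{th:small} does resemble theirs in one respect: the characteristic matters only when polynomials of degree less than $p$ are differentiated.

\section{Proof of the incidence theorems (Theorems \ref{th:triples} and \ref{th:small})}

\subsection{Proof of Theorem \ref{th:small}}
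We estimate the dimension of one cokernel in two ways. The comparison with the line at infinity is modelled on Yoshinaga's work on line arrangements \cite{Yosh}. The Wronskian count is of the kind used by Guruswami and Kopparty \cite{GuKo}.

\begin{proof}[Proof of Theorem \ref{th:small}]
After extending scalars, we may assume that $\F$ is infinite. Let $v_1,\dots,v_n$ be vectors representing the points of $P$, with weights $m_1,\dots,m_n$. Choose three generic linear forms on $V$, and scale $v_i$ so that their values on it are $(\alpha_i,\beta_i,1)$. In $S=\F[x,y]$, put $L_i=y-\alpha_ix-\beta_i$. The slopes $\alpha_i$ are distinct, and three of the affine lines $L_i=0$ are concurrent exactly when the corresponding points of $P$ are collinear. Thus each special line $\ell$ gives a point $q_\ell\in\F^2$ at which all $L_i$ with $v_i\in\ell$ vanish, and the points $q_\ell$ are distinct.

Let $\cC$ be the cokernel of the map of $S$-modules
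\[
\Theta\colon\Hom_\F(V,S)\to\bigoplus_{i=1}^nS/(L_i^{m_i}),\qquad f\mapsto (f(v_i))_{i}.
\]

\emph{The upper bound.} Filter both sides by degree. The associated graded map is obtained by replacing each $L_i$ with $y-\alpha_ix$, and $\dim\cC$ is at most the dimension of its cokernel. Set $x=1$ and $y=z$. In degree $t-1$, the target of the graded map has dimension $\sum_i\min(t,m_i)$, and its rank is the rank $h_t$ of
\[
\Theta_t\colon\Hom_\F(V,\F[z]_{<t})\to Z:=\bigoplus_{i=1}^n\F[z]/\big((z-\alpha_i)^{m_i}\big).
\]
Since $\dim Z=\sum_im_i=rK$, we obtain
\begin{equation}\label{eq:coker}
\dim\cC\le\sum_{t\ge1}\Big(\sum_i\min(t,m_i)-h_t\Big)=\sum_{t\ge1}(rK-h_t)-\sum_i\binom{m_i}{2}.
\end{equation}

We claim that $\Theta_t$ is injective for $t\le K-n$. Suppose that $f\ne0$ is in its kernel, and let $d=\dim f(V)$. Then $\ker f$ has dimension $r-d$, so the vectors $v_i$ outside it have total weight at least $Kd$. Choose a basis of $f(V)$ with distinct degrees $e_1<\dots<e_d<t$. The leading coefficient of its Wronskian is a nonzero multiple of $\prod_{i<j}(e_j-e_i)$, which is nonzero in $\F$ because $t\le K$. So the Wronskian is a nonzero polynomial of degree less than $dt$. Up to a scalar, it does not depend on the basis. If $f(v_i)\neq0$, we may include $f(v_i)$ in a basis, and hence the Wronskian vanishes at $\alpha_i$ to order at least $m_i-d+1$. Therefore $dt>Kd-n(d-1)$, and so $t>K-n$. This proves the claim.

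It follows that $h_t=rt$ for $t\le t_0:=\max(K-n,0)$, and that $rK-h_{t_0}\le rn$. By the Chinese remainder theorem, the image of $\Hom_\F(V,\F)$ generates $Z$ as an $\F[z]$-module. If $h_{t+1}=h_t$ with $t\ge1$, the image of $\Theta_t$ is stable under multiplication by $z$, and so it equals $Z$. Hence $h_t$ increases strictly until it reaches $rK$. Now \eqref{eq:coker} gives
\begin{equation}\label{eq:upper}
\dim\cC\le r\binom K2+\frac{r^2n^2}{2}-\sum_i\binom{m_i}2=\frac12\Big(rK^2-\sum_im_i^2+r^2n^2\Big).
\end{equation}

\emph{The lower bound.} For a special line $\ell$, let $\cC_\ell$ be the cokernel of the map obtained from $\Theta$ by keeping only the summands with $v_i\in\ell$. It is a quotient of $\cC$, so it has finite dimension. It is also graded, in coordinates centred at $q_\ell$, and is therefore killed by a power of the maximal ideal of $q_\ell$. These ideals are distinct, so $\cC$ maps onto $\bigoplus_\ell\cC_\ell$.

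The map defining $\cC_\ell$ factors through $\Hom_\F(\ell,S)$, and $\dim\ell=2$. Thus the part of $\cC_\ell$ in degree $t-1$ has dimension at least $\sum_{v_i\in\ell}\min(t,m_i)-2t$. Write $a=a_\ell$ and $B=B_\ell$. This quantity is at least $Bt/a$ when $t\le a$, and at least $B-2j$ when $t=a+j$. Hence
\[
\dim\cC_\ell\ge\frac{B(a+1)}{2}+\sum_{j\ge1}\max(B-2j,0)\ge\frac{B(a+1)}2+\frac{B^2}{4}-\frac B2=\frac{B(B+2a)}4 .
\]
Summing over $\ell$ and comparing with \eqref{eq:upper} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:triples}}
Points of weight zero may always be discarded. For distinct $u,v\in P$, let $uv$ be the line they span, and put
\[
\rho_w(u,v):=1-\frac{w_u+w_v}{w(uv)},\qquad\rho_w(u,u):=0,\qquad D_w(u):=\sum_vw_v\,\rho_w(u,v).
\]
For a collinear triple $\tau=\{x,y,z\}$ on a line $\ell$, put $\gamma_w(\tau)=w_xw_yw_z/w(\ell)$. Let $\gamma_w(\ell)$ be the sum of $\gamma_w(\tau)$ over the triples on $\ell$. Directly from the definitions,
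\begin{equation}\label{eq:degree}
\sum_{\tau\ni u}\gamma_w(\tau)=\tfrac12w_uD_w(u),\qquad\sum_{u,v\in P\cap\ell}w_uw_v\,\rho_w(u,v)=6\gamma_w(\ell),\qquad\sum_uw_uD_w(u)=6Q(w).
\end{equation}
It is convenient to add a diagonal term to $Q$, and to work with
\[
E(w):=Q(w)+\frac12\sum_xw_x^2 .
\]

For a subspace $W$, let $w|_W$ be the restriction of $w$ to the points in $W$. Let $P/W$ be the configuration formed by the images $\bar u$ in $V/W$ of the points $u\not\subset W$. It carries the weight $w/W$, obtained by adding the weights of points with the same image. A \emph{minor} of $P$ is a subset of some $P/W$, where $W$ is spanned by points of $P$. A minor of a minor is a minor, and every minor has at most $|P|$ points. Define
\[
R=R(P):=\max\{E(w)/|w|\colon w\ne0\text{ is a feasible weight on a minor of }P\}.
\]
The maximum exists by compactness, since there are finitely many minors and $E(w)/|w|\to0$ as $w\to0$. A single point of weight one shows that $R\ge1/2$. We will prove the following form of Theorem \ref{th:triples}.

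\begin{theorem}\label{th:R}
Every configuration $P$ of $n$ points satisfies $R(P)\ll\lambda(n)$.
\end{theorem}

\subsubsection*{Collinear triples under projection}
We begin with a variational formula for $\gamma_w(\ell)$. Place the points of $P\cap\ell$ at distinct positions on a circle. Let $\sigma(u,v,s)=\pm1$ be the orientation of the triple $(u,v,s)$, with $\sigma=0$ if two entries agree. Call an antisymmetric real function $\phi$ on pairs a \emph{primitive} if
\[
\phi(u,v)+\phi(v,s)+\phi(s,u)=\sigma(u,v,s)\qquad\text{for all }u,v,s.
\]
For each point $s$, the function $\sigma(\cdot,\cdot,s)$ is a primitive. So is the average
\[
\phi_w(u,v):=\frac1{w(\ell)}\sum_sw_s\,\sigma(u,v,s),
\]
which satisfies $|\phi_w|\le\rho_w$. Write $\|\phi\|_w^2=\sum_{\{u,v\}}w_uw_v\,\phi(u,v)^2$, where the sum is over unordered pairs of distinct points on $\ell$.

\begin{lemma}\label{lem:line}
Every primitive $\phi$ satisfies $\|\phi\|_w^2=\gamma_w(\ell)+\|\phi-\phi_w\|_w^2$. Consequently:
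\begin{enumerate}
\item[(a)] if $w_uw_v\le c\,w'_uw'_v$ for all distinct $u,v$ on $\ell$, then $\gamma_w(\ell)\le c\,\gamma_{w'}(\ell)$;
\item[(b)] for each point $s$ of $P\cap\ell$, we have $\gamma_w(\ell)\le\sum_{\{u,v\}\not\ni s}w_uw_v$;
\item[(c)] $\partial\gamma_w(\ell)/\partial w_u\le\sum_{v\in P\cap\ell}w_v\,\rho_w(u,v)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Averaging over the cyclic permutations of $(u,v,s)$, we find that
\[
\langle\phi,\phi_w\rangle_w=\frac1{2w(\ell)}\sum_{u,v,s}w_uw_vw_s\,\phi(u,v)\sigma(u,v,s)=\frac1{6w(\ell)}\sum_{u,v,s}w_uw_vw_s\,\sigma(u,v,s)^2=\gamma_w(\ell).
\]
This also holds for $\phi=\phi_w$, and the identity follows. In particular, $\gamma_w(\ell)$ is the minimum of $\|\phi\|_w^2$ over all primitives. This gives (a). For (b), take $\phi=\sigma(\cdot,\cdot,s)$. For (c), increase $w_u$ while keeping the test function $\phi_w$ fixed.
\end{proof}

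By (a), both $Q$ and $E$ are increasing in the weights. By (b), $E(w)\le|w|^2/2$.

\begin{lemma}\label{lem:proj}
For every positive weight $w$ and every subspace $W$,
\[
E(w)+\tfrac13\Delta_W\le E(w|_W)+E(w/W),\quad\text{where}\quad\Delta_W:=\sum_{\{u,v\}\colon uv\cap W=0}w_uw_v\big(\rho_{w/W}(\bar u,\bar v)-\rho_w(u,v)\big)^2 .
\]
\end{lemma}
\begin{proof}
The lines inside $W$ contribute $Q(w|_W)$ to $Q(w)$. If $\ell$ meets $W$ in a point, then the points of $\ell$ outside $W$ all have the same image. By Lemma \ref{lem:line}(b), these lines contribute at most
\[
\sum_{\{u,v\}\colon\bar u=\bar v}w_uw_v=\frac12\sum_{x\in P/W}(w/W)_x^2-\frac12\sum_{u\not\subset W}w_u^2 .
\]
It remains to show that $Q(w/W)\ge\sum_{\ell\cap W=0}\gamma_w(\ell)+\Delta_W/3$.

Give the points of $P/W$ independent uniform positions on the circle. A line $\ell$ with $\ell\cap W=0$ projects injectively, so its points inherit positions. The function $\psi(u,v)=\phi_{w/W}(\bar u,\bar v)$ is then a primitive on $\ell$. Applying Lemma \ref{lem:line} first in $P/W$ and then in $P$, we get
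\[
Q(w/W)=\sum_{\{u,v\}\colon uv\cap W=0}w_uw_v\,\psi(u,v)^2=\sum_{\ell\cap W=0}\big(\gamma_w(\ell)+\|\psi-\phi_w\|_w^2\big).
\]
Condition on the positions of $\bar u$ and $\bar v$. For every other point $s$ of $P/W$, the sign $\sigma(\bar u,\bar v,s)$ has the same conditional mean $\kappa$, and $\kappa$ is uniformly distributed on $[-1,1]$. Thus $\psi(u,v)-\phi_w(u,v)$ has conditional mean $\kappa(\rho_{w/W}(\bar u,\bar v)-\rho_w(u,v))$. Since $\Ex\kappa^2=1/3$, Jensen's inequality completes the proof.
\end{proof}

To handle weights that are not feasible, we use the standard decomposition by density; see \cite{Fuji}.

\begin{lemma}\label{lem:filt}
Let $w$ be a positive weight on a minor $N$ of $P$. There are subspaces $0=W_0\subset\dots\subset W_h$, spanned by points of $N$ and with $W_h$ the span of $N$, and numbers $\theta_1>\dots>\theta_h>0$, with the following properties. Put $w^{(j)}=(w|_{W_j})/W_{j-1}$ and $d_j=\dim W_j/W_{j-1}$.
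\begin{enumerate}
\item[(a)] $|w^{(j)}|=\theta_jd_j$, and $w^{(j)}/\theta_j$ is feasible.
\item[(b)] $E(w^{(j)})\le R\,\theta_j|w^{(j)}|$, and $E(w)\le\sum_jE(w^{(j)})$.
\item[(c)] For $\theta>0$, the largest subspace maximizing $w(U)-\theta\dim U$ is $W_j$, where $j$ is the number of indices with $\theta_j\ge\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $g(U)=w(U)-\theta\dim U$ satisfies
\begin{equation}\label{eq:super}
g(U+U')+g(U\cap U')\ge g(U)+g(U'),
\end{equation}
so its maximizers are closed under sums. Let $\theta_1$ be the maximum of $w(U)/\dim U$, let $W_1$ be the largest subspace attaining it, and repeat with $w/W_1$. This gives (a), and the $\theta_j$ decrease strictly because each $W_j$ is chosen largest. Part (b) follows from (a), the definition of $R$, the homogeneity of $E$, and Lemma \ref{lem:proj}. Finally, (a) gives
\[
g(U)\le\sum_j(\theta_j-\theta)\dim\big((U\cap W_j)/(U\cap W_{j-1})\big)
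\]
for $U\subset W_h$, with equality when $U$ is one of the $W_j$. This implies (c).
\end{proof}

\subsubsection*{Passing to a pencil}
The next proposition produces a minor in which a positive proportion of the pairs are special. Put $\eta=10^{-6}$.

\begin{proposition}\label{prop:pencil}
If $R\ge10^5$, then some minor of $P$ carries a feasible weight $w'$ with $|w'|\ge R/2$ and $Q(w')\ge\eta|w'|^2$.
\end{proposition}
\begin{proof}
Choose a minor $N$ and a positive feasible weight $w$ on it with $E(w)=R|w|$. We drop the subscript $w$ from $\rho$, $D$, and $\gamma$.

First, all degrees are large. Decreasing $w_u$ preserves feasibility, so extremality gives $\partial E/\partial w_u\ge R$. Since $w_u\le1$, Lemma \ref{lem:line}(c) shows that
\begin{equation}\label{eq:mindeg}
D(u)\ge\sum_vw_v\,\rho(u,v)^2\ge R-1\ge R/2\qquad\text{for all }u\in N.
\end{equation}

Next, projecting from a point $y\in N$ changes $\rho$ very little. We have $(w/y)(U)\le\dim U+1$ for every subspace $U$ of the quotient. Apply Lemma \ref{lem:filt} to $w/y$, and call the pieces $w^{(j)}$. Then $\theta_1\le2$ and $\sum_{\theta_j>1}(|w^{(j)}|-d_j)\le1$. Since $\theta_j|w^{(j)}|=|w^{(j)}|+\theta_j(|w^{(j)}|-d_j)$, it follows that
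\[
E(w/y)\le R\sum_j\theta_j|w^{(j)}|\le R(|w|+2)=E(w)+2R.
\]
Lemma \ref{lem:proj} now gives
\begin{equation}\label{eq:Delta}
\Delta_y\le3\big(2R+\tfrac12\big)\le9R .
\end{equation}

For $u\in N$, the function $f_u=\rho(u,\cdot)$ takes values in $[0,1]$ and is supported on the pencil of special lines through $u$. We measure how far a function $f$ is from being constant on collinear triples by
\[
\cD(f):=\sum_\tau\gamma(\tau)\sum_{\{v,v'\}\subset\tau}(f(v)-f(v'))^2=\sum_\ell\sum_{y\in N\cap\ell}\frac{w_y}{w(\ell)}\sum_{\{v,v'\}\subset(N\cap\ell)\setminus\{y\}}w_vw_{v'}(f(v)-f(v'))^2 .
\]
We claim that
\begin{equation}\label{eq:dirichlet}
\sum_uw_u\,\cD(f_u)\le22R|w| .
\end{equation}
Suppose that $u$ is not on $\ell$, and fix $y\in N\cap\ell$. All other points $v$ of $\ell$ have the same image in $N/y$, so $\rho_{w/y}(\bar u,\bar v)$ does not depend on $v$. A variance is at most the mean square distance from any constant, and therefore
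\[
\frac1{w(\ell)}\sum_{\{v,v'\}\subset(N\cap\ell)\setminus\{y\}}w_vw_{v'}(f_u(v)-f_u(v'))^2\le\sum_{v\in(N\cap\ell)\setminus\{y\}}w_v\big(\rho(u,v)-\rho_{w/y}(\bar u,\bar v)\big)^2 .
\]
By \eqref{eq:Delta}, the terms with $u$ not on $\ell$ contribute at most $\sum_yw_y\cdot2\Delta_y\le18R|w|$ to \eqref{eq:dirichlet}. The three squared differences of three numbers in $[0,1]$ sum to at most $2$, and $w(\ell)\le2$. So the terms with $u$ on $\ell$ contribute at most $\sum_\ell2w(\ell)\gamma(\ell)\le4R|w|$. This proves the claim.

By \eqref{eq:degree}, we also have $\sum_uw_uD(u)\le6R|w|$. Markov's inequality provides a point $u$ with
\[
D(u)\le18R\qquad\text{and}\qquad\cD(f_u)\le66R .
\]
Put $f=f_u$ and $w'_v=w_vf(v)$. Then $w'$ is feasible, and $|w'|=D(u)$ lies in $[R/2,18R]$. By \eqref{eq:mindeg} and the Cauchy--Schwarz inequality,
\[
\sum_vw_vf(v)^3\ge\frac{(R/2)^2}{18R}=\frac R{72}.
\]
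For $a,b,c\in[0,1]$, we have $abc\ge\frac13(a^3+b^3+c^3)-\frac12\big((a-b)^2+(b-c)^2+(c-a)^2\big)$. Using $w'(\ell)\le w(\ell)$, and then \eqref{eq:degree} and \eqref{eq:mindeg}, we obtain
\[
Q(w')\ge\sum_\tau\gamma(\tau)\prod_{v\in\tau}f(v)\ge\frac16\sum_vw_vD(v)f(v)^3-\frac12\cD(f)\ge\frac{R^2}{864}-33R\ge\frac{R^2}{2000}.
\]
Since $|w'|\le18R$, the last quantity is at least $\eta|w'|^2$.
\end{proof}

\subsubsection*{Dense configurations}
Put $T=192/\eta$. If $\F$ has characteristic zero, then for the rest of this section $p$ denotes the integer $\max(n,2^{4T})$. With this convention, Theorem \ref{th:small} applies with $K=p$ in all cases, and $1+\log_pn\le2\lambda(n)$.

\begin{lemma}\label{lem:bounded}
Suppose that $p\ge T^3$. Let $b$ be a feasible weight on a configuration of rank at most $T$, all of whose values are at least $p^{-1/2}$. Then $Q(b)\le8T$.
\end{lemma}
\begin{proof}
Let the configuration have $n'$ points and span a space of dimension $r$. Then $n'\le Tp^{1/2}$. The integers $m_x=\lfloor pb_x\rfloor$ satisfy $m_x\ge pb_x/2$ and $m(U)\le p\dim U$. By \eqref{eq:super}, the subspaces where equality holds are closed under sums. So if $|m|<rp$, some point lies in none of them, and we can increase its weight by one. We may therefore assume that $|m|=rp$.

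Lemma \ref{lem:line}(b), with $s$ the heaviest point, gives $\gamma_m(\ell)\le a_\ell B_\ell+B_\ell^2/2$. By Lemma \ref{lem:line}(a) and Theorem \ref{th:small},
\[
\tfrac14p^2Q(b)\le Q(m)\le rp^2+r^2n'^2\le Tp^2+T^4p\le2Tp^2 .\qedhere
\]
\end{proof}

We will reach configurations of this kind by taking the marginals of a random basis. The tool for this is the following theorem.

\begin{theorem}[Huh--Schr\"oter--Wang, \cite{HSW}]\label{th:HSW}
Give the elements of a matroid positive weights, and choose a basis $\cB$ with probability proportional to the product of its weights. For distinct elements $x$ and $y$,
\[
\Pr(x\in\cB,\,y\in\cB)\Pr(x\notin\cB,\,y\notin\cB)\le2\Pr(x\in\cB,\,y\notin\cB)\Pr(x\notin\cB,\,y\in\cB).
\]
\end{theorem}

Multiplying $\Pr(x,y\in\cB)$ by the sum of the four probabilities above, we deduce that
\begin{equation}\label{eq:HSW}
\Pr(x,y\in\cB)\le2\Pr(x\in\cB)\Pr(y\in\cB).
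\end{equation}

\begin{proposition}\label{prop:dense}
Let $w$ be a positive feasible weight on a configuration $N$ of at most $n$ points. If $Q(w)\ge\eta|w|^2$, then $|w|\ll\lambda(n)$.
\end{proposition}
\begin{proof}
Put $\mu=w/|w|$, $\epsilon=\eta/T$, and $J=\lfloor\epsilon|w|/T\rfloor$. Then $Q(\mu)\ge\eta$, and every subspace of dimension at most $JT$ has $\mu$-measure at most $\epsilon$. Let $x,y_1,y_2,\dots$ be independent points with law $\mu$, and let $Y_j$ be the span of $y_1,\dots,y_j$. Define $H_j=0$ if $x\subset Y_j$, and otherwise
\[
H_j=-\log\big(\mu(Y_j+x)-\mu(Y_j)\big).
\]
In the second case, $e^{-H_j}$ is the weight of the image of $x$ in $N/Y_j$. The sequence $H_j$ is therefore nonnegative and nonincreasing. Moreover, $\Ex H_0$ is the entropy of $\mu$, which is at most $\log n$. We will show that
\begin{equation}\label{eq:drop}
\Ex(H_j-H_{j+T-1})\gg\log p\qquad\text{whenever }j+T\le JT.
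\end{equation}
Summing over $j=0,T,\dots,(J-1)T$ then gives $J\ll\log_pn$, which proves the proposition.

Condition on $Y_j$, and put $\nu=\mu/Y_j$. We have $\mu(Y_j)\le\epsilon$, and every value of $\nu$ is at most $\epsilon$. By Lemma \ref{lem:proj},
\[
Q(\nu)\ge\eta-\epsilon^2/2-\epsilon/2\ge\eta/2 .
\]
Let $z_1,\dots,z_T$ be the images of $y_{j+1},\dots,y_{j+T-1},x$ in the quotient by $Y_j$. Set $\rho_\nu=0$ when one of its arguments is the zero subspace. By \eqref{eq:degree}, $\Ex\rho_\nu(z_i,z_{i'})=6Q(\nu)\ge3\eta$ for $i\ne i'$.

Suppose first that $p<2^{4T}$. If $z_1$ and $z_T$ are distinct points, spanning a line $\ell$, then
\[
H_j-H_{j+1}=\log\frac{\nu(\ell)-\nu_{z_1}}{\nu_{z_T}}\ge\log\frac{\nu(\ell)}{\nu_{z_1}+\nu_{z_T}}\ge\rho_\nu(z_1,z_T).
\]
Since $p$ is bounded, \eqref{eq:drop} follows.

Now suppose that $p\ge2^{4T}$. Let $\cG$ be the event that $z_1,\dots,z_T$ are independent points. It fails with probability at most $T\epsilon=\eta$, so
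\begin{equation}\label{eq:good}
\Ex\big[\mathbf 1_\cG\,\rho_\nu(z_1,z_2)\big]\ge2\eta .
\end{equation}
Condition on $\cG$ and on the span $U$ of $z_1,\dots,z_T$. Then $\cB=\{z_1,\dots,z_T\}$ is a random basis of $U$, chosen from the points of $N/Y_j$ with probability proportional to the product of its $\nu$-weights. Its ordering is uniformly random. The marginals $b_u=\Pr(u\in\cB)$ form a feasible weight with $|b|=T$.

For distinct points $u,v$ on a line $\ell\subset U$, we have $\Pr(u,v\in\cB)=c_\ell\,\nu_u\nu_v$, where $c_\ell$ depends only on $\ell$ and $U$. By \eqref{eq:HSW} and Lemma \ref{lem:line}(a), $c_\ell\gamma_\nu(\ell)\le2\gamma_b(\ell)$. Hence \eqref{eq:degree} gives
\[
\Ex[\rho_\nu(z_1,z_2)\mid\cG,U]=\frac{6\sum_{\ell\subset U}c_\ell\gamma_\nu(\ell)}{T(T-1)}\le\frac{24\,Q(b)}{T^2}.
\]
Call $u$ \emph{light} if $b_u<p^{-1/2}$, and let $\beta$ be the conditional probability that $z_T$ is light. The light points have total $b$-weight $\beta T$. Since $D_b\le T$, the triples containing a light point contribute at most $\beta T^2/2$ to $Q(b)$, by \eqref{eq:degree}. Deleting the light points can only increase the contribution of each remaining triple, so these contribute at most $8T$ by Lemma \ref{lem:bounded}. Therefore
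\[
\Ex[\rho_\nu(z_1,z_2)\mid\cG,U]\le\frac{192}{T}+12\beta=\eta+12\beta .
\]
Comparing this with \eqref{eq:good}, we see that with probability at least $\eta/12$ the event $\cG$ holds and $z_T$ is light.

Fix such an outcome, and let $U'$ be the span of $z_1,\dots,z_{T-1}$. Regard the $z_i$ as fixed, and let $\cB$ be a fresh random basis of $U$. Conditioning $\cB$ to contain a given element amounts to contracting that element. Thus $T-1$ applications of \eqref{eq:HSW} give
\[
\frac{\nu_{z_T}}{\nu(U)-\nu(U')}=\Pr(z_T\in\cB\mid z_1,\dots,z_{T-1}\in\cB)\le2^{T-1}b_{z_T}\le p^{-1/4}.
\]
The left side equals $\exp(H_{j+T-1}-H_j)$. Hence $\Ex(H_j-H_{j+T-1})\ge(\eta/48)\log p$, which is \eqref{eq:drop}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:R} and \ref{th:triples}]
We may assume that $R\ge10^5$. Applying Proposition \ref{prop:dense} to the weight given by Proposition \ref{prop:pencil}, we get $R\le2|w'|\ll\lambda(n)$. In particular, every feasible weight $w$ on $P$ satisfies $Q(w)\le R|w|\ll\lambda(n)|w|$.
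\end{proof}

\section{Proof of the Sylvester--Gallai theorems (Theorems \ref{th:main} and \ref{th:delta})}
We first convert the bound on $R=R(P)$ into a count of special pairs.

\begin{lemma}\label{lem:pairs}
Let $w$ be a weight on a minor $N$ of $P$ with all values at least one, and use the notation of Lemma \ref{lem:filt}. Let $N_j$ be the set of points of $N$ that lie in $W_j$ but not in $W_{j-1}$. The number of ordered special pairs $(x,x')$ of $N$ with $x\in N_j$ and $x'\subset W_j$ is at most $22R\,\theta_j^2d_j$.
\end{lemma}
\begin{proof}
Such a pair spans a line inside $W_j$ with $s\ge3$ points of $N$, at most one of which lies in $W_{j-1}$. Let $\mathbf 1$ be the unit weight on $N_j$.

If none of the $s$ points lies in $W_{j-1}$, the line carries $s(s-1)\le18\gamma_{\mathbf 1}(\ell)$ pairs. By Lemma \ref{lem:proj} and monotonicity,
\[
Q(\mathbf 1)\le E(\mathbf 1/W_{j-1})\le E(w^{(j)}).
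\]
Otherwise, the line carries $(s-1)^2\le4\binom{s-1}2$ of the pairs being counted, and its $s-1$ points in $N_j$ have the same image modulo $W_{j-1}$. The number of unordered pairs in $N_j$ with a common image is at most $\frac12\sum_x(w^{(j)}_x)^2\le E(w^{(j)})$.

The total is thus at most $22E(w^{(j)})$, and the result follows from Lemma \ref{lem:filt}(a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:delta}]
Let $r=\rank P$, and apply Lemma \ref{lem:pairs} to the unit weight on $P$, with $j=h$. The set $N_h$ has $\theta_hd_h$ points, and each of them has at least $\delta(n-1)$ special partners. Hence $\delta(n-1)\le22R\theta_h$. On the other hand, $n=\sum_j\theta_jd_j\ge\theta_hr$. It follows that $r\le44R/\delta$, and Theorem \ref{th:R} completes the proof.
\end{proof}

For Theorem \ref{th:main}, we choose independent points one at a time. We keep track of a weighted count of the points that can still be added.

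\begin{proof}[Proof of Theorem \ref{th:main}]
Call $I\subset P$ \emph{isolated} if it is independent and its span $\langle I\rangle$ contains no other point of $P$. An $\SG_k$-closed configuration has no isolated set of size $k$. Let $r=\rank P$. By Theorem \ref{th:R}, it suffices to find an isolated set of size $k$ when $r\ge180Rk$.

Let $I$ be isolated. Weight each point of $P/\langle I\rangle$ by its number of preimages, and apply Lemma \ref{lem:filt}. For $x\in P\setminus I$, put $\omega_I(x)=1/\theta_j$, where $j$ is the least index with $\bar x\subset W_j$. Put $\omega_I=0$ on $I$. Then
\begin{equation}\label{eq:total}
\omega_I(P)=\sum_jd_j=r-|I| .
\end{equation}

We claim that $\omega_{I'}\le\omega_I$ whenever $I\subset I'$ are isolated. Fix $\theta>0$, and let $g(U)=|P\cap U|-\theta\dim U$. Let $U$ and $U'$ be the largest maximizers of $g$ among the subspaces containing $\langle I\rangle$ and $\langle I'\rangle$, respectively. By Lemma \ref{lem:filt}(c), the points of $P$ in $U$ are those with $\omega_I\le1/\theta$, and likewise for $U'$. By \eqref{eq:super},
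\[
g(U+U')-g(U')\ge g(U)-g(U\cap U')\ge0 .
\]
Hence $U\subset U'$. Since $\theta$ was arbitrary, the claim follows.

Let $X_I$ be the set of $x\in P\setminus I$ such that $I\cup\{x\}$ is isolated. These are the points that share their image in $P/\langle I\rangle$ with no other point. Put $\Psi(I)=\omega_I(X_I)$, so that $\Psi(\emptyset)=r$.

For $y\in X_I$, let $S_y$ be the set of $x\in X_I$ such that $(\bar x,\bar y)$ is a special pair of $P/\langle I\rangle$. If $I'=I\cup\{y\}$, then $X_{I'}=X_I\setminus(S_y\cup\{y\})$. By the claim and \eqref{eq:total}, the function $\omega_I-\omega_{I'}$ is nonnegative and has total mass one. Since $\omega_{I'}(y)=0$, we obtain
\begin{equation}\label{eq:step}
\Psi(I')=\omega_{I'}(X_I\setminus S_y)\ge\Psi(I)-\omega_I(S_y)-1 .
\end{equation}
If $\bar x$ and $\bar y$ both lie in $W_j$, then $\omega_I(x)\omega_I(y)\le\theta_j^{-2}$. Grouping the pairs by the least such $j$ and applying Lemma \ref{lem:pairs}, we get
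\[
\sum_{y\in X_I}\omega_I(y)\,\omega_I(S_y)\le2\sum_j22R\,d_j\le44Rr .
\]
So if $\Psi(I)\ge r/2$, there is a point $y\in X_I$ with $\omega_I(S_y)\le88R$. For this point, \eqref{eq:step} gives $\Psi(I')\ge\Psi(I)-90R$.

Starting from $I=\emptyset$, we can therefore add a point whenever $90R|I|\le r/2$. When $r\ge180Rk$, this produces an isolated set of size $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kelly}]
Suppose that $P$ has rank $r$ and that every subspace $U$ contains at most $n\dim U/r$ points of $P$. Let $m$ be a positive multiple of $r$ with $K=nm/r\le p$. Theorem \ref{th:small}, with all weights equal to $m$, gives
\begin{equation}\label{eq:equal}
\sum_{s\ge2}s(s-2)t_s\le\frac{2n^2}{r}-2n+\frac{2r^2n^2}{m^2}.
\end{equation}
We also have $\sum_{s\ge2}s(s-1)t_s=n(n-1)$.

For the first statement, suppose that $\rank P\ge4$. By restricting to the span of four independent points, we may assume that $r=4$. If $x\in P$ lies outside a subspace $U$, then the lines joining $x$ to the points of $P\cap U$ show that $|P\cap(U+x)|\ge2|P\cap U|$. Hence a subspace of dimension $d\in\{1,2,3\}$ contains at most $2^{d-4}n\le dn/4$ points.

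Take a multiple $m$ of $4$ with $5\sqrt n\le m<5\sqrt n+4$, so that $K\le2n^{3/2}\le p$. Since $t_2=0$, the left side of \eqref{eq:equal} is at least $n(n-1)/2$. The right side is at most $n^2/2-2n+32n/25$, which is smaller. This is a contradiction.

For the second statement, take $r=3$ and $m=9n$, so that $K=3n^2$. The last term of \eqref{eq:equal} is $2/9$. All the other terms are multiples of $1/3$, so the last term may be dropped. It follows that $\sum_sst_s\ge n^2/3+n$, and hence that $\sum_ss(s-4)t_s\le-4n$. This is the stated inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDWY}
B. Barak, Z. Dvir, A. Wigderson, and A. Yehudayoff, \textit{Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes}, Proceedings of the 43rd ACM Symposium on Theory of Computing (2011), 519--528.

\bibitem{BDSS}
A. Bhattacharyya, Z. Dvir, S. Saraf, and A. Shpilka, \textit{Tight lower bounds for linear 2-query LCCs over finite fields}, Combinatorica, \textbf{36} (2016), 1--36.

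\bibitem{BE}
W. Bonnice and M. Edelstein, \textit{Flats associated with finite sets in $\mathbb P^d$}, Nieuw Archief voor Wiskunde, \textbf{15} (1967), 11--14.

\bibitem{dBP}
M. de Borbon and D. Panov, \textit{A Miyaoka--Yau inequality for hyperplane arrangements}, preprint (2024).

\bibitem{BKT}
J. Bourgain, N. H. Katz, and T. Tao, \textit{A sum-product estimate in finite fields, and applications}, Geometric and Functional Analysis, \textbf{14} (2004), 27--57.

\bibitem{DGOS}
Z. Dvir, A. Garg, R. Oliveira, and J. Solymosi, \textit{Rank bounds for design matrices with block entries and geometric applications}, Discrete Analysis, 2018:5.

\bibitem{DSW}
Z. Dvir, S. Saraf, and A. Wigderson, \textit{Improved rank bounds for design matrices and a new proof of Kelly's theorem}, Forum of Mathematics, Sigma, \textbf{2} (2014), e4.

\bibitem{Fuji}
S. Fujishige, \textit{Lexicographically optimal base of a polymatroid with respect to a weight vector}, Mathematics of Operations Research, \textbf{5} (1980), 186--196.

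\bibitem{GK}
J. Geelen and M. E. Kroeker, \textit{A Sylvester--Gallai-type theorem for complex-representable matroids}, Discrete \& Computational Geometry (2025).

\bibitem{GuKo}
V. Guruswami and S. Kopparty, \textit{Explicit subspace designs}, Combinatorica, \textbf{36} (2016), 161--185.

\bibitem{Hansen}
S. Hansen, \textit{A generalization of a theorem of Sylvester on the lines determined by a finite point set}, Mathematica Scandinavica, \textbf{16} (1965), 175--180.

\bibitem{Hirz}
F. Hirzebruch, \textit{Arrangements of lines and algebraic surfaces}, Arithmetic and Geometry, Vol. II, Birkh\"auser (1983), 113--140.

\bibitem{HSW}
J. Huh, B. Schr\"oter, and B. Wang, \textit{Correlation bounds for fields and matroids}, Journal of the European Mathematical Society, \textbf{24} (2022), 1335--1351.

\bibitem{KS}
N. Kayal and S. Saraf, \textit{Blackbox polynomial identity testing for depth 3 circuits}, Proceedings of the 50th IEEE Symposium on Foundations of Computer Science (2009), 198--207.

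\bibitem{Kelly}
L. M. Kelly, \textit{A resolution of the Sylvester--Gallai problem of J.-P. Serre}, Discrete \& Computational Geometry, \textbf{1} (1986), 101--104.

\bibitem{Langer}
A. Langer, \textit{Logarithmic orbifold Euler numbers of surfaces with applications}, Proceedings of the London Mathematical Society, \textbf{86} (2003), 358--396.

\bibitem{Langer2}
A. Langer, \textit{Bogomolov's inequality for Higgs sheaves in positive characteristic}, Inventiones Mathematicae, \textbf{199} (2015), 889--920.

\bibitem{Lewko}
M. Lewko, \textit{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023 (2026).

\bibitem{LPV}
B. Lund, T. Pham, and L. A. Vinh, \textit{Orthogonal projections and incidence bounds over prime fields}, arXiv:2311.05148 (2023).

\bibitem{Mader}
W. Mader, \textit{Homomorphies\"atze f\"ur Graphen}, Mathematische Annalen, \textbf{178} (1968), 154--168.

\bibitem{MX}
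C. Miao and R. Xie, \textit{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190 (2026).

\bibitem{SS}
N. Saxena and C. Seshadhri, \textit{From Sylvester--Gallai configurations to rank bounds: improved blackbox identity test for depth-3 circuits}, Journal of the ACM, \textbf{60}(5) (2013), Article 33.

\bibitem{Yosh}
M. Yoshinaga, \textit{On the freeness of 3-arrangements}, Bulletin of the London Mathematical Society, \textbf{37} (2005), 126--134.

\end{thebibliography}
\end{document}
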